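# Polarizing the Trace Distance at Every Inverse-Polynomial Gap via Wire-Tap Coding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wire-tap coset coding is applied to the polarization problem of statistical zero knowledge. Two circuits prepare quantum states whose trace distance is either at least $\alpha$ or at most $\beta$. It is shown that the distance can be driven exponentially close to 1 or to 0, respectively, in time polynomial in $1/(\alpha-\beta)$. Hence trace distance testing and fidelity testing belong to QSZK at every inverse-polynomial gap. The best previous general method has a cost exponential in $1/(\alpha-\beta)$. For classical black-box polarization, this exponential cost is proved to be necessary.

## I. Introduction

A secrecy-achieving scheme for symmetric degraded wire-tap channels is given by Hof and Shamai in [1]. Its codeword is the sum of a message part, a fixed public part, and a part generated by random bits. Following the principle of Wyner [2], the random bits use up the capacity of the eavesdropper, so that none is left for the message. A receiver of larger capacity recovers the message in spite of them. One encoder thus hides the message on one side of a capacity threshold and reveals it on the other.

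A similar dichotomy is required in the theory of zero knowledge. Two distributions or quantum states are described by circuits, and their distance is promised to be at least $\alpha$ or at most $\beta$. A *polarization* turns them into a pair which is almost perfectly distinguishable in the first case and almost identical in the second. For constants with $\alpha^2>\beta$, polarizations are given by Sahai and Vadhan [3] and by Watrous [4]. They underlie the complete problems for the classes SZK and QSZK. Whether a gap $\epsilon=\alpha-\beta>0$ suffices is a question going back to [3].

Holenstein and Renner [5] relate polarization to one-way secret-key agreement, and show that *oblivious* methods require $\alpha^2>\beta$. The range $\alpha^2-\beta\ge1/\mathrm{poly}(n)$ is covered classically in [6], and the range $\alpha^2-\sqrt{2\ln2}\,\beta\ge1/\mathrm{poly}(n)$ is covered for quantum states in [7]. Recently, Hu and Liu [8] removed the square in both settings by approximating the distance with a signed sum of entropies. Their coefficients have total size $2^{O(1/\epsilon)}$, which allows gaps down to order $1/\log n$. For a general inverse-polynomial gap, the quantum problem has been known to lie in QIP(2), and a better bound is asked for in [7].

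The quantum problem is settled in this paper, with a cost polynomial in $1/\epsilon$. From the two circuits, a symmetric channel is built whose capacity is, up to a small error, a known increasing affine function of the trace distance. Close pairs then play the eavesdropper, far pairs play the legitimate user, and a coset code of the form in [1] separates them. The use of a signed sum of entropies is shared with [8]. The new element is the choice of states: the two purifications are compressed to a suitable dimension and placed in a block matrix whose determinant depends on the *difference* of the two density operators.

The second part of the paper concerns classical samplers. Lower bounds against arbitrary black-box polarization for $\alpha^2<\beta$ are left open in [9]. It is proved here that $2^{\Omega(1/\epsilon)}$ queries are needed, which matches the cost in [8]. In particular, the classical result of [8] cannot be extended to any gap $o(1/\log n)$ by a relativizing argument.

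Section II collects definitions and tools. The quantum scheme is constructed and analyzed in Section III. The classical lower bound is proved in Section IV, and remaining questions are listed in Section V.

## II. Preliminaries

### A. The Polarization Problem

The trace norm and the Frobenius norm are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$. The trace distance is $D(\rho_0,\rho_1)=\frac12\|\rho_0-\rho_1\|_1$, and the same symbol denotes statistical distance. Put $\eta(\lambda)=-\lambda\ln\lambda$, so that the entropy of a state is $S(\tau)=\operatorname{Tr}\eta(\tau)$.

A matrix $B$ defines the bipartite vector $|B\rangle\!\rangle=\sum_{i,j}B_{ij}|i\rangle|j\rangle$. Tracing out its right half leaves $BB^\dagger$, and $(X\otimes Y)|B\rangle\!\rangle=|XBY^{\mathsf T}\rangle\!\rangle$.

A circuit of size $n$ has at most $n$ qubits, initially zero, and at most $n$ gates among Hadamard, CNOT and $\mathrm{diag}(1,e^{i\pi/4})$. It *prepares* the reduced state of its output qubits. Replacing each phase gate by its seventh power gives the *conjugate circuit*, whose final vector is the complex conjugate of the original one.

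**Definition 1 (Polarization).** An $(\alpha,\beta,k)$-polarization maps circuits preparing $\rho_0,\rho_1$ to circuits preparing $\xi_0,\xi_1$ such that
$$
D(\rho_0,\rho_1)\ge\alpha\ \Rightarrow\ D(\xi_0,\xi_1)\ge1-2^{-k},\qquad
D(\rho_0,\rho_1)\le\beta\ \Rightarrow\ D(\xi_0,\xi_1)\le2^{-k}.
$$

The promise problem of deciding between $D(\rho_0,\rho_1)\ge\alpha$ and $D(\rho_0,\rho_1)\le\beta$ is denoted by $\mathrm{QSD}[\alpha,\beta]$. The classes SZK and QSZK consist of the promise problems with classical and quantum honest-verifier statistical zero-knowledge proofs. Only the following facts about them are used.

**Theorem 1 ([4]).** *A $(0.9,0.1,k)$-polarization is computable in time $\mathrm{poly}(n,k)$, and $\mathrm{QSD}[0.9,0.1]$ is complete for QSZK. Its membership in QSZK holds relative to every oracle.*

**Theorem 2 ([3]; see also [9]).** *For every oracle $O$ and every promise problem in $\mathrm{SZK}^O$, there are two probabilistic polynomial-time oracle samplers with the following property. On all sufficiently long inputs, their outputs have distance at least $0.9$ on one side of the promise and at most $0.1$ on the other.*

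**Definition 2 (Symmetric channel).** A symmetric channel is specified by a $q$-qubit state $\rho$ and a set of $\ell$ of its qubits. An input $v\in\mathbb F_2^{2\ell}$ selects a Pauli operator $U_v$ on these qubits, and the output is $U_v\rho U_v^\dagger$. The average output $\bar\rho$ is obtained from $\rho$ by replacing the $\ell$ qubits with maximally mixed ones, so it commutes with every $U_v$. The capacity of the channel is
$$C=S(\bar\rho)-S(\rho).$$

### B. Sketches and Eigenvalue Perturbation

The following random matrix is the CountSketch of [10], with an extra sign which is convenient for its quantum implementation.

**Definition 3 (Sketch).** Let $K$ be a power of 2. Choose independently and uniformly an affine map $h:\mathbb F_2^n\to\mathbb F_2^{\log_2K}$, a polynomial $p:\mathbb F_2^n\to\mathbb F_2$ of degree at most 3, and a vector $w\in\mathbb F_2^n$. The sketch with seed $(h,p,w)$ is the real $K\times2^n$ matrix
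$$\Gamma=\sum_{y\in\mathbb F_2^n}(-1)^{p(y)+w\cdot y}\,|h(y)\rangle\langle y|.$$

**Lemma 1 (see, e.g., [11]).** *For every matrix $B$ with $2^n$ rows,*
$$\mathbb E\,B^\dagger\Gamma^{\mathsf T}\Gamma B=B^\dagger B,\qquad
\mathbb E\|B^\dagger\Gamma^{\mathsf T}\Gamma B-B^\dagger B\|_2^2\le\frac{2\|B\|_2^4}{K}.$$

*Proof.* Put $b_y=B^\dagger|y\rangle$ and $\sigma_y=(-1)^{p(y)+w\cdot y}$. The difference of the two matrices is
$$\sum_{y<y'}\sigma_y\sigma_{y'}\,1\{h(y)=h(y')\}\,(b_yb_{y'}^\dagger+b_{y'}b_y^\dagger).$$
The signs are four-wise independent and uniform, so the summands have mean zero and are uncorrelated. Each has mean squared norm at most $4\|b_y\|^2\|b_{y'}\|^2/K$. Summing gives the bound. ∎

**Lemma 2 ([12], [13]).** *Let $X$ be Hermitian, and let $Y$ be a matrix of the same size with real eigenvalues. Their eigenvalue lists can be ordered so that their Euclidean distance is at most $\sqrt2\|X-Y\|_2$. If $Y$ is Hermitian, the factor $\sqrt2$ may be dropped.*

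*Proof.* The Hermitian case is the Hoffman–Wielandt inequality [12]. In general, write $Y=Y_0+Z$ in a Schur basis, with $Y_0$ real diagonal and $Z$ strictly upper triangular. The Hermitian and anti-Hermitian parts of $Y-X$ are
$$E_1=Y_0-X+\tfrac12(Z+Z^\dagger),\qquad E_2=\tfrac12(Z-Z^\dagger).$$
Since $\|Z+Z^\dagger\|_2=\|Z-Z^\dagger\|_2$, it follows that $\|Y_0-X\|_2\le\|E_1\|_2+\|E_2\|_2\le\sqrt2\|Y-X\|_2$. Now apply the Hermitian case to $X$ and $Y_0$. ∎

## III. The Proposed Scheme: The Quantum Case

### A. A Symmetric Channel Whose Capacity Measures the Trace Distance

Let two circuits of size $n$ prepare $\rho_0$ and $\rho_1$. After padding, their output registers and their remaining registers have $n$ qubits each. Write the final vectors as $|\Psi_0\rangle\!\rangle$ and $|\Psi_1\rangle\!\rangle$, so that $\rho_b=\Psi_b\Psi_b^\dagger$ and $\|\Psi_b\|_2=1$. Put
$$\Delta=\tfrac12(\rho_0-\rho_1),\qquad D=D(\rho_0,\rho_1)=\|\Delta\|_1\le1.$$
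Fix an accuracy $\gamma$ such that $1/\gamma\ge12$ is an integer, and define
$$N=\frac{n+3/\gamma}{\gamma},\qquad x_j=\frac{e^{-j\gamma}}{\gamma},\quad 0\le j\le N.$$
The following elementary inequalities are used repeatedly:
$$\frac{u^2}{1+u^2}\le\ln(1+u^2)\le\min\{u^2,\ |u|,\ 2\sqrt{|u|}\},\qquad u\in\mathbb R.\tag{1}$$

#### Splitting into Scales

For a Hermitian matrix $X$ and a scale $x>0$, let
$$F_x(X)=x\ln\det\bigl(I+X^2/x^2\bigr).$$
By (1), $0\le F_x(\Delta)\le\|\Delta\|_1\le1$.

**Proposition 1.**
$$\Bigl|D-\frac\gamma\pi\sum_{j=1}^NF_{x_j}(\Delta)\Bigr|\le3\gamma.$$

*Proof.* Let $\delta_i$ be the eigenvalues of $\Delta$, and put $\Phi(t)=F_{e^t}(\Delta)$. The identity $\int_0^\infty\ln(1+\delta^2/x^2)\,dx=\pi|\delta|$ gives $\int_{\mathbb R}\Phi=\pi D$. By (1) and the Cauchy–Schwarz inequality,
$$\Phi(t)\le e^{-t},\qquad \Phi(t)\le2e^{t/2}\sum_i\sqrt{|\delta_i|}\le2e^{t/2}2^{n/2}.$$
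The integral over $t>\ln x_0$ is therefore at most $\gamma$. Since $x_N\le\gamma^2e^{-n}$, the integral over $t<\ln x_N$ is at most $4\gamma$.

With $u_i=\delta_ie^{-t}$, one has $\Phi'(t)=\Phi(t)-2e^t\sum_iu_i^2/(1+u_i^2)$. Hence $|\Phi'|\le\Phi$ by (1). The Riemann sum $\gamma\sum_{j=1}^N\Phi(\ln x_j)$ thus differs from the remaining integral by at most $\gamma\int|\Phi'|\le\pi\gamma$. After division by $\pi$, the total error is at most $(5+\pi)\gamma/\pi<3\gamma$. ∎

#### Compression at a Given Scale

Fix $x\in\{x_1,\dots,x_N\}$, and choose a power of two $K$ with
$$N^2\le Kx\le3N^2.\tag{2}$$
Then $K\ge2$ and $\log K\le\mathrm{poly}(n,1/\gamma)$. Let $\Gamma_1,\Gamma_2$ be independent sketches with $K$ rows. Their joint seed $\omega$ is uniform on the set $\Omega$ of all bit strings of some polynomial length. Define
$$
A=\frac1{\sqrt2}\begin{pmatrix}\Gamma_1\Psi_0\Gamma_2^{\mathsf T}&\Gamma_1\Psi_1\Gamma_2^{\mathsf T}\end{pmatrix},\qquad
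J=\begin{pmatrix}I_K&0\\0&-I_K\end{pmatrix},\qquad
\hat\Delta=AJA^\dagger .
$$
By Lemma 1, $\mathbb E\|A\|_2^2=1$. The dimension $K$ may be far below the rank of $\Delta$, but the contribution of the scale $x$ survives the compression.

**Proposition 2.** $\ \mathbb E\,|F_x(\hat\Delta)-F_x(\Delta)|\le10/N$.

*Proof.* By the lower bound in (1), the function $u\mapsto\sqrt{\ln(1+u^2)}$ is 1-Lipschitz. Consequently, if Hermitian matrices $X,Y$ have eigenvalue lists $\lambda,\mu$, in any order and padded with zeros, then
$$\bigl|\sqrt{F_x(X)}-\sqrt{F_x(Y)}\bigr|\le\|\lambda-\mu\|_2/\sqrt x.\tag{3}$$

Write $\hat\Delta=\Gamma_1\Delta'\Gamma_1^{\mathsf T}$, where
$$\Delta'=\tfrac12\bigl(\Psi_0\Gamma_2^{\mathsf T}\Gamma_2\Psi_0^\dagger-\Psi_1\Gamma_2^{\mathsf T}\Gamma_2\Psi_1^\dagger\bigr).$$
Lemma 1 and Minkowski's inequality give $\mathbb E\|\Delta'-\Delta\|_2^2\le2/K$. By Lemma 2 and (3),
$$\mathbb E\bigl(\sqrt{F_x(\Delta')}-\sqrt{F_x(\Delta)}\bigr)^2\le\frac2{Kx}.\tag{4}$$
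For a vector $c$, Lemma 1 gives $\mathbb E\|\Gamma_2c\|^4\le(1+2/K)\|c\|^4$. Moreover, $\|\Delta'\|_1\le\frac12\sum_b\|\Gamma_2\Psi_b^\dagger\|_2^2$. Minkowski's inequality over the columns of the two matrices $\Psi_b^\dagger$ therefore yields
$$\mathbb E\|\Delta'\|_1^2\le1+2/K\le2.\tag{5}$$

Now fix $\Gamma_2$. Let $B=|\Delta'|^{1/2}$, and let $V$ be the sign of $\Delta'$, taken to be $+1$ on its kernel. Then $\hat\Delta=(\Gamma_1B)(VB\Gamma_1^{\mathsf T})$ has the same nonzero eigenvalues, with algebraic multiplicity, as
$$VB\Gamma_1^{\mathsf T}\Gamma_1B=\Delta'+V\bigl(B\Gamma_1^{\mathsf T}\Gamma_1B-B^2\bigr).$$
In particular, the last matrix has real eigenvalues. Since $V$ is unitary and $\|B\|_2^2=\|\Delta'\|_1$, Lemmas 1 and 2 together with (3) and (5) give
$$\mathbb E\bigl(\sqrt{F_x(\hat\Delta)}-\sqrt{F_x(\Delta')}\bigr)^2\le\frac{4\,\mathbb E\|\Delta'\|_1^2}{Kx}\le\frac8{Kx}.\tag{6}$$
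By (2), (4) and (6), the variable $Z=\sqrt{F_x(\hat\Delta)}-\sqrt{F_x(\Delta)}$ satisfies $\mathbb EZ^2\le18/N^2$. As $F_x(\Delta)\le1$ and $N\ge12$,
$$\mathbb E|F_x(\hat\Delta)-F_x(\Delta)|\le2\,\mathbb E|Z|+\mathbb EZ^2\le\frac{6\sqrt2}N+\frac{18}{N^2}\le\frac{10}N.\qquad∎$$

#### From Determinants to Entropies

The matrix $\hat\Delta$ is quadratic in $A$. It is next realized as a Schur complement in a matrix which is affine in $A$ and $A^\dagger$. Such linearizations are familiar from random matrix theory [14]. Put $s=\sqrt x$, $z=x/N^6$, and
$$H=H_\omega=\begin{pmatrix}isI_K&A\\A^\dagger&sJ\end{pmatrix}.$$
This is a $3K\times3K$ matrix. Let
$$W=\mathbb E\|H\|_2^2=3Kx+2,\qquad W'=W+3Kz.$$
By (2), $W\le W'\le10N^2$. Define two states, each with a classical register holding the seed:
$$
\tau_x=\frac1{W|\Omega|}\sum_\omega|\omega\rangle\langle\omega|\otimes H_\omega H_\omega^\dagger,\qquad
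\tau_x'=\frac1{W'|\Omega|}\sum_\omega|\omega\rangle\langle\omega|\otimes(H_\omega H_\omega^\dagger+zI).
$$
Finally, define a constant which does not depend on $\Psi_0,\Psi_1$:
$$c_x=N^6\bigl(W'\ln(W'|\Omega|)-W\ln(W|\Omega|)\bigr)-3Kx(1+\ln x).$$

**Proposition 3.**
$$\bigl|F_x(\Delta)-N^6\bigl(WS(\tau_x)-W'S(\tau_x')\bigr)-c_x\bigr|\le20/N.$$

*Proof.* The Schur complement of the block $sJ$ is
$$\Sigma=isI-AJA^\dagger/s=(ixI-\hat\Delta)/s.$$
Since $\hat\Delta$ is Hermitian, $\Sigma$ is invertible and $\Sigma^{-1}$ has operator norm at most $1/s$. Also $|\det H|^2=s^{4K}|\det\Sigma|^2=x^{3K}\det(I+\hat\Delta^2/x^2)$, that is,
$$x\ln\det(HH^\dagger)=3Kx\ln x+F_x(\hat\Delta).\tag{7}$$
The block inversion formula reads
$$H^{-1}=\begin{pmatrix}0&0\\0&J/s\end{pmatrix}+\begin{pmatrix}I\\-JA^\dagger/s\end{pmatrix}\Sigma^{-1}\begin{pmatrix}I&-AJ/s\end{pmatrix}.$$
Hölder's inequality gives $\|H^{-1}\|_1\le2K/s+(K+\|A\|_2^2/x)/s$. Hence
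$$s^3\,\mathbb E\|H^{-1}\|_1\le3Kx+1\le10N^2.\tag{8}$$

For $\lambda>0$,
$$\frac{\eta(\lambda)-\eta(\lambda+z)}z=\frac1z\int_0^z\bigl(1+\ln(\lambda+u)\bigr)du=1+\ln\lambda+r(\lambda),$$
where $0\le r(\lambda)\le\ln(1+z/\lambda)\le\sqrt{z/\lambda}$ by (1). Sum this identity over the eigenvalues of $HH^\dagger$, multiply by $x$, and use (7):
$$N^6\bigl(\operatorname{Tr}\eta(HH^\dagger)-\operatorname{Tr}\eta(HH^\dagger+zI)\bigr)=3Kx(1+\ln x)+F_x(\hat\Delta)+r_\omega.\tag{9}$$
Here $0\le r_\omega\le x\sqrt z\,\|H^{-1}\|_1=s^3\|H^{-1}\|_1/N^3$. By (8), $\mathbb E\,r_\omega\le10/N$.

Since both states are block diagonal,
$$\mathbb E\operatorname{Tr}\eta(HH^\dagger)=W\bigl(S(\tau_x)-\ln(W|\Omega|)\bigr),$$
$$\mathbb E\operatorname{Tr}\eta(HH^\dagger+zI)=W'\bigl(S(\tau_x')-\ln(W'|\Omega|)\bigr).$$
Take expectations in (9) and apply Proposition 2. ∎

**Remark 1 (On the need for compression).** Without the sketches, the diagonal blocks of $H$ would have weight $3\cdot2^nx$, and the coefficients of the entropies could be exponentially large. Under (2), the dimension is large enough for Proposition 2 and small enough to keep $W$ polynomial.

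#### Preparation of the States

A sketch with a fixed seed is generally not an isometry. Nevertheless, no postselection is needed.

**Proposition 4.** *For every $\delta>0$, circuits preparing $\tau_x$ and $\tau_x'$ within trace distance $\delta$ can be computed in time $\mathrm{poly}(n,1/\gamma,\log(1/\delta))$.*

*Proof.* Given $h$ and $p$, map $|y\rangle$ to $(-1)^{p(y)}|y\rangle|h(y)\rangle$, and apply Hadamard gates to the first register. This implements, with all work qubits returned to zero, the isometry
$$|y\rangle\ \mapsto\ 2^{-n/2}\sum_w|w\rangle\otimes\Gamma_{h,p,w}|y\rangle.$$
Prepare the descriptions of two pairs $(h,p)$ in uniform superposition, and apply the corresponding isometries to the two halves of $|\Psi_b\rangle\!\rangle$. The result is the unit vector
$$|\Omega|^{-1/2}\sum_\omega|\omega\rangle\,|B_\omega\rangle\!\rangle\tag{10}$$
with $B_\omega=\Gamma_1\Psi_b\Gamma_2^{\mathsf T}$.

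The sketches are real. Using the conjugate circuit and then swapping the two $K$-dimensional registers therefore gives (10) with $B_\omega=(\Gamma_1\Psi_b\Gamma_2^{\mathsf T})^\dagger$. A uniform superposition of seeds, together with a maximally entangled state, gives (10) with $B_\omega=I_K/\sqrt K$. All these vectors are produced on the same three registers, with clean work qubits.

View $H_\omega$ as a $3\times3$ array of $K\times K$ blocks. Block $(a,a')$ is one of the above matrices $B_\omega$ times a known scalar $c_{aa'}$, and $\sum|c_{aa'}|^2=W$. Prepare $W^{-1/2}\sum c_{aa'}|a\rangle|a'\rangle$, and run the appropriate preparation of (10) controlled on $(a,a')$. Assigning $a$ to the left half and $a'$ to the right half gives
$$(W|\Omega|)^{-1/2}\sum_\omega|\omega\rangle\,|H_\omega\rangle\!\rangle.$$
Copy $\omega$ in the computational basis, and discard the copy and the right half. What remains is $\tau_x$. The same procedure for the $3\times6$ block array $(H_\omega\ \ \sqrt z\,I_{3K})$ gives $\tau_x'$.

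These circuits have polynomially many gates, each acting on a bounded number of qubits and having efficiently computable entries. The Solovay–Kitaev theorem [15] compiles them to accuracy $\delta$. ∎

#### The Channel

**Proposition 5.** *In time $\mathrm{poly}(n,1/\gamma)$ one can compute a circuit specifying a symmetric channel, an integer $M$ with $1/\gamma\le M\le\mathrm{poly}(n,1/\gamma)$, and a rational number $c$, such that the capacity $C$ of the channel satisfies*
$$\bigl|C/M-c-D(\rho_0,\rho_1)\bigr|\le10\gamma.$$

*Proof.* By Propositions 1 and 3, the distance $D$ is within $3\gamma+20\gamma/\pi<9.5\gamma$ of
$$c'+\sum_{j=1}^N\bigl(a_jS(\tau_{x_j})-a_j'S(\tau_{x_j}')\bigr),$$
where $c'$ and the coefficients $0<a_j,a_j'\le N^8$ are efficiently computable.

Let $q_0$ bound the number of qubits of these states, and put $M=8Nq_0/\gamma$. Rounding every coefficient up to a multiple of $1/M$ changes the sum by at most $\gamma/4$. Replace the states by their approximations from Proposition 4. By Fannes' inequality [15], a sufficiently small inverse-polynomial $\delta$ changes the sum by at most $\gamma/8$.

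With these replacements, define
$$\tau_+=\bigotimes_j\tau_{x_j}^{\otimes Ma_j},\qquad\tau_-=\bigotimes_j(\tau_{x_j}')^{\otimes Ma_j'}.$$
The sum then equals $c'+(S(\tau_+)-S(\tau_-))/M$. Let $|\psi\rangle$ be the final vector of the circuit for $\tau_+$, including its non-output qubits. In Definition 2, take $\rho=|\psi\rangle\langle\psi|\otimes\tau_-$, and let the Pauli operators act on the $\ell$ qubits which carry $\tau_+$ and $\tau_-$.

One has $S(\rho)=S(\tau_-)$. The two halves of $|\psi\rangle$ have equal entropies, so $S(\bar\rho)=\ell\ln2+S(\tau_+)$. Therefore
$$C=\ell\ln2+S(\tau_+)-S(\tau_-).$$
Choose a rational $c$ within $\gamma/8$ of $(\ell\ln2)/M-c'$. ∎

### B. A Polarization Property for Every Gap

**Theorem 3.** *Let $0\le\beta<\alpha\le1$ be rational, and put $\epsilon=\alpha-\beta$. For circuits of size $n$, an $(\alpha,\beta,k)$-polarization is computable deterministically in time polynomial in $n$, $k$, $1/\epsilon$ and the bit lengths of $\alpha$ and $\beta$.*

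*Proof.* By Theorem 1, it suffices to obtain the output distances $0.9$ and $0.1$. A coset code for a one-bit message is constructed in Part I. The message is shown to be secret when $D\le\beta$ in Part II, and decodable when $D\ge\alpha$ in Part III.

#### Part I: The code construction

Apply Proposition 5 with $1/\gamma=\lceil40/\epsilon\rceil$, and let $R$ be an integer nearest to $M\bigl(c+\frac{\alpha+\beta}2\bigr)$. Since $M(\epsilon/2-10\gamma)\ge10M\gamma\ge10$,
$$D\ge\alpha\ \Rightarrow\ C\ge R+1,\qquad D\le\beta\ \Rightarrow\ C\le R-1.\tag{11}$$
If $R<0$, the second case is impossible, and two orthogonal states are output. Assume from now on that $R\ge0$. The channel has $q$ output qubits and $C\le q$, so $R$ is polynomially bounded.

The channel is used $t=10^5(q+2)^2$ times. Choose an integer $k^*$ with
$$e^{tR}\le2^{k^*}\le4e^{tR}.$$
Draw a binary $k^*\times2\ell t$ matrix $G$ and vectors $\mathbf g,\mathbf b\in\mathbb F_2^{2\ell t}$, independently and uniformly. These are public. A message $u\in\{0,1\}$ is encoded, with private uniform bits $\mathbf r\in\mathbb F_2^{k^*}$, into
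$$\mathbf v(u,\mathbf r)=u\,\mathbf g+\mathbf b+\mathbf rG.\tag{12}$$
Let $\rho_{\mathbf v}$ denote the output of the $t$ channel uses on input $\mathbf v$, and define
$$\xi_u=\mathbb E_{G,\mathbf g,\mathbf b}\Bigl[\,|G,\mathbf g,\mathbf b\rangle\langle G,\mathbf g,\mathbf b|\otimes2^{-k^*}\sum_{\mathbf r}\rho_{\mathbf v(u,\mathbf r)}\Bigr].$$
Circuits for $\xi_0$ and $\xi_1$ are computable in polynomial time.

For the analysis, put $S_0=S(\rho)$ and $S_1=S(\bar\rho)$. Let $\Pi$ be the spectral projector of $\bar\rho^{\otimes t}$ for the eigenvalues between $e^{-t(S_1+1/4)}$ and $e^{-t(S_1-1/4)}$. Let $\Pi_{\mathbf v}$ be the corresponding projector of $\rho_{\mathbf v}$, with $S_0$ in place of $S_1$.

For a distribution $P$ on $2^q$ points and $Y\sim P$, the probability that $-\ln P(Y)>q\ln2+a$ is at most $e^{-a}$. Hence $-\ln P(Y)$ has variance at most $(q+2)^2$. By Chebyshev's inequality,
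$$\operatorname{Tr}\Pi\bar\rho^{\otimes t}\ge1-\lambda,\qquad\operatorname{Tr}\Pi_{\mathbf v}\rho_{\mathbf v}\ge1-\lambda,\qquad\lambda=\frac{16(q+2)^2}t=1.6\cdot10^{-4}.$$
The projector $\Pi$ commutes with the encoding Pauli operators. Thus $\operatorname{Tr}\Pi\rho_{\mathbf v}$ does not depend on $\mathbf v$, and equals $\operatorname{Tr}\Pi\bar\rho^{\otimes t}$. The gentle measurement lemma [16] then gives $\|\rho_{\mathbf v}-\Pi\rho_{\mathbf v}\Pi\|_1\le2\sqrt\lambda$. The operator $\tilde\rho_{\mathbf v}=\Pi\Pi_{\mathbf v}\rho_{\mathbf v}\Pi_{\mathbf v}\Pi$ consequently satisfies
$$\|\rho_{\mathbf v}-\tilde\rho_{\mathbf v}\|_1\le2\sqrt\lambda+\lambda<0.04,\tag{13}$$
$$\operatorname{Tr}\tilde\rho_{\mathbf v}^2\le e^{-t(S_0-1/4)},\qquad\operatorname{rank}\tilde\rho_{\mathbf v}\le e^{t(S_0+1/4)}.\tag{14}$$

#### Part II: Secrecy for close states

Suppose that $D\le\beta$. For a fixed $u$, the $2^{k^*}$ codewords in (12) are uniform and pairwise independent. Let $\tilde\rho$ be the average of $\tilde\rho_{\mathbf v}$ over all $\mathbf v$. By (14),
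$$\mathbb E\Bigl\|2^{-k^*}\sum_{\mathbf r}\tilde\rho_{\mathbf v(u,\mathbf r)}-\tilde\rho\Bigr\|_2^2\le2^{-k^*}e^{-t(S_0-1/4)}.$$
The operator inside the norm is supported on the range of $\Pi$, whose dimension is at most $e^{t(S_1+1/4)}$. By the Cauchy–Schwarz inequality and (11), its expected trace norm is at most
$$e^{t(C+1/2-R)/2}\le e^{-t/4}.$$
The operator $\tilde\rho$ is the same for both messages. Together with (13), this gives $D(\xi_0,\xi_1)\le0.04+e^{-t/4}<0.1$.

#### Part III: Decoding for far states

Suppose that $D\ge\alpha$. Given the public code, let $P$ project onto the sum of the supports of the operators $\tilde\rho_{\mathbf v(0,\mathbf r)}$. The decoder measures $P$ and declares $u=0$ on acceptance. By (13), it accepts $\xi_0$ with probability at least $0.96$.

The projector $P$ depends only on $(G,\mathbf b)$. It satisfies $P\le\Pi$ and, by (14), has rank at most $2^{k^*}e^{t(S_0+1/4)}$. Given $(G,\mathbf b,\mathbf r)$, the codeword $\mathbf v(1,\mathbf r)$ is uniform. The probability of accepting $\xi_1$ is therefore
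$$\mathbb E\operatorname{Tr}P\bar\rho^{\otimes t}\le2^{k^*}e^{t(S_0+1/4)}e^{-t(S_1-1/4)}\le4e^{t(R-C+1/2)}\le4e^{-t/2}.$$
Hence $D(\xi_0,\xi_1)\ge0.96-4e^{-t/2}>0.9$. ∎

**Remark 2 (On the coding step).** The encoder (12) is the coset encoder of [1] with a public random matrix in place of the polar matrix. This avoids computing the good indices of a channel which is given only by a circuit. The estimates in Parts II and III are of the kind used for quantum wire-tap channels in [17]. The step from an entropy difference to a polarized pair is also available through quantum expanders [18]. The polynomial dependence on the gap comes from Proposition 5.

**Corollary 1 (Trace distance and fidelity testing).** *Let $\alpha(n),\beta(n)$ be polynomial-time computable, with $\alpha(n)-\beta(n)\ge1/\mathrm{poly}(n)$.*

1. *$\mathrm{QSD}[\alpha,\beta]$ belongs to QSZK. It is QSZK-complete if also $\beta$ and $1-\alpha$ are at least $1/\mathrm{poly}(n)$.*
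2. *Deciding whether the fidelity $\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$ is at least $\alpha$ or at most $\beta$ belongs to QSZK.*

*Proof.* Membership in the first item follows from Theorems 1 and 3. Hardness follows from Theorem 1, since the polarized errors are exponentially small.

For the second item, prepare $(|0\rangle|\Psi_0\rangle\!\rangle\pm|1\rangle|\Psi_1\rangle\!\rangle)/\sqrt2$, and discard the original output register. The two resulting states differ by $|0\rangle\langle1|\otimes X+|1\rangle\langle0|\otimes X^\dagger$, where $X=(\Psi_1^\dagger\Psi_0)^{\mathsf T}$. Their trace distance is $\|X\|_1=\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$, so the first item applies. ∎

**Remark 3 (On classical inputs and oracles).** A classical sampler yields a circuit for a diagonal state. Statistical distance testing with an inverse-polynomial gap is therefore in QSZK. This holds relative to every classical oracle, because an oracle gate is real and its controlled version costs two queries.

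## IV. A Lower Bound for the Classical Case

It is now shown that Theorem 3 has no black-box analogue with classical samplers.

### A. The Query Model and the Hard Instances

Let $\mathcal X=\{0,1\}^{2n}$ and $\mathcal Y=\{0,1\}^n$. An oracle $f$ assigns to each position $p\in\mathcal X$ a pair $f(p)=(y_p,b_p)$, consisting of a label $y_p\in\mathcal Y$ and a sign $b_p\in\{\pm1\}$. The two input distributions are those of $(y_p,b_p)$ and $(y_p,-b_p)$ for a uniform $p$. Each is sampled with one query, and their distance is
$$D(f)=\frac1{|\mathcal X|}\sum_{y\in\mathcal Y}\Bigl|\sum_{p:\,y_p=y}b_p\Bigr|.$$

**Definition 4 (Separating samplers).** A $T$-query sampler is an algorithm which tosses finitely many coins, makes at most $T$ adaptive queries to $f$, and produces an output. Its running time is unrestricted. Two samplers with output laws $P_0^f,P_1^f$ *separate* $\alpha$ from $\beta$ if $D(P_0^f,P_1^f)\ge0.9$ on one of the sets $\{f:D(f)\ge\alpha\}$ and $\{f:D(f)\le\beta\}$, and $D(P_0^f,P_1^f)\le0.1$ on the other.

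The samplers may choose, hash or reveal the positions they query, so non-oblivious methods are included. Queries made by a deterministic reduction while it constructs the samplers can be repeated by the samplers themselves.

For a probability measure $\mu$ on $[-1,1]$, a random oracle is drawn as follows. First, independent biases $\theta_y\sim\mu$ are chosen for all labels. Then, independently for each position, $y_p$ is uniform and $b_p$ has mean $\theta_{y_p}$. Expectation over this oracle is denoted by $\mathbb E_\mu$.

Given the biases, the inner sum in $D(f)$ has mean $2^n\theta_y$ and variance at most $2^n$. The average of the $|\theta_y|$ has variance at most $2^{-n}$. Hence
$$\mathbb E_\mu\Bigl|D(f)-\int|\theta|\,d\mu\Bigr|\le2\cdot2^{-n/2}.\tag{15}$$

The biases are chosen by the moment-matching method of nonsmooth estimation. The next statement is the dual form of Bernstein's lower bound on polynomial approximation of $|\theta|$, after rescaling the interval.

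**Lemma 3 ([19], [20]).** *There is a constant $c_0>0$ with the following property. For every integer $d\ge1$, there are probability measures $\nu_0,\nu_1$ on $[-\frac14,\frac14]$ which have equal moments up to order $d$ and satisfy $\int|\theta|\,d\nu_1-\int|\theta|\,d\nu_0\ge c_0/d$.*

### B. An Analyticity Property of Classical Samplers

For $U,V\ge0$, put $\varphi(U,V)=UV/(U+V)$, with $\varphi(0,0)=0$. Its partial derivatives lie in $[0,1]$, and $\frac12\min(U,V)\le\varphi(U,V)\le\min(U,V)$. For a pair of samplers, define
$$\Lambda(f)=\sum_o\varphi\bigl(P_0^f(o),P_1^f(o)\bigr),$$
where $o$ ranges over the outputs. Then
$$\tfrac12\bigl(1-D(P_0^f,P_1^f)\bigr)\le\Lambda(f)\le1-D(P_0^f,P_1^f).\tag{16}$$

For a function of finitely many signs $b_p$, let $\mathsf E_\theta$ denote its sum against the weights $\prod_p\frac{1+\theta b_p}2$. This is a polynomial in $\theta$, and it is an expectation when $\theta\in[-1,1]$.

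**Lemma 4.** *Let $U=a_0+\sum_pu_p(b_p)$ and $V=a_1+\sum_pv_p(b_p)$, where all the terms are nonnegative. For every complex $\theta$ with $|\theta|\le\frac12$,*
$$\bigl|\mathsf E_\theta\,\varphi(U,V)-\varphi(a_0,a_1)\bigr|\le27\sum_p\mathsf E_0[u_p+v_p].$$

*Proof.* By continuity, assume that $a_0,a_1>0$. Put $U_t=a_0+t\sum_pu_p$ and $V_t=a_1+t\sum_pv_p$. Differentiating in $t$ and using $r^{-2}=\int_0^\infty se^{-sr}ds$ gives
$$\varphi(U,V)-\varphi(a_0,a_1)=\int_0^1\!\!\int_0^\infty s\sum_p\bigl(u_pV_t^2+v_pU_t^2\bigr)e^{-s(U_t+V_t)}\,ds\,dt.\tag{17}$$

Let $e_p$ be a sign minimizing $u_p+v_p$. Let $\mathsf E_*$ be the expectation for independent signs with $\Pr(b_p=e_p)=\frac34$. Every nonnegative function $g$ of one sign satisfies
$$|\mathsf E_\theta g|\le\tfrac34\bigl(g(1)+g(-1)\bigr)\le3\,\mathsf E_*g.$$
The particular function $g_p=e^{-st(u_p+v_p)}$ is largest at $e_p$, for all $s$ and $t$. It therefore satisfies the stronger bound
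$$|\mathsf E_\theta g_p|\le\frac{g_p(e_p)+g_p(-e_p)}2+\frac{g_p(e_p)-g_p(-e_p)}4=\mathsf E_*g_p.$$

Expand the squares in (17). Each resulting term is a nonnegative constant times a product of nonnegative functions of single signs. All but at most three of these factors equal $g_p$. The modulus of its $\mathsf E_\theta$-value is thus at most 27 times its $\mathsf E_*$-value. Summing, integrating, and using (17) again,
$$\bigl|\mathsf E_\theta\varphi(U,V)-\varphi(a_0,a_1)\bigr|\le27\,\mathsf E_*\bigl[\varphi(U,V)-\varphi(a_0,a_1)\bigr]\le27\sum_p\mathsf E_*[u_p+v_p].$$
Finally, $\mathsf E_*[u_p+v_p]\le\mathsf E_0[u_p+v_p]$ by the choice of $e_p$. ∎

**Proposition 6.** *Let $\mu_j=a\nu_j+(1-a)\nu$ for $j=0,1$, where $\nu_0,\nu_1$ are as in Lemma 3, $0\le a\le1$, and $\nu$ is any probability measure on $[-1,1]$. Every pair of $T$-query samplers satisfies*
$$|\mathbb E_{\mu_1}\Lambda-\mathbb E_{\mu_0}\Lambda|\le108\,T\,2^{-d}+2\,T^2\,2^{-n}.$$

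*Proof.* It may be assumed that no query is repeated. Change the law of $\theta_y$ from $\mu_0$ to $\mu_1$, one label at a time, and consider the step for a label $y$. For any fixed biases, the values $f(p)$ are independent and have uniform labels. Each new query therefore has label $y$ with conditional probability $2^{-n}$.

Let $\mathcal X_y=\{p:y_p=y\}$. Remove from $P_0^f$ and $P_1^f$ the runs which query $\mathcal X_y$ at least twice. The expected mass removed from the two samplers together is at most $2\binom T2 2^{-2n}$. Since the partial derivatives of $\varphi$ lie in $[0,1]$, the expectation of $\Lambda$ changes by at most $T^22^{-2n}$, both before and after the step.

Condition on all the labels and on the signs outside $\mathcal X_y$. The law of these data is unaffected by the step. A run which queries $\mathcal X_y$ only at $p$ is unchanged if the other signs in $\mathcal X_y$ are altered. The remaining probabilities of an output $o$ thus have the form
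$$U_o=a_{0,o}+\sum_{p\in\mathcal X_y}u_{o,p}(b_p),\qquad V_o=a_{1,o}+\sum_{p\in\mathcal X_y}v_{o,p}(b_p).$$
Here the constants account for the runs which avoid $\mathcal X_y$, and all terms are nonnegative. Define
$$Q(\theta)=\sum_o\bigl(\mathsf E_\theta\varphi(U_o,V_o)-\varphi(a_{0,o},a_{1,o})\bigr),\qquad m=\sum_{o,p}\mathsf E_0[u_{o,p}+v_{o,p}].$$
The mean of $m$ is the sum, over the two samplers, of the probability of exactly one query in $\mathcal X_y$ when $\theta_y=0$. Hence $\mathbb E\,m\le2T2^{-n}$.

By Lemma 4, $|Q(\theta)|\le27m$ on the disk $|\theta|\le\frac12$. By Cauchy's estimate, the coefficient of $\theta^i$ in $Q$ has modulus at most $27m2^i$. On $[-\frac14,\frac14]$, the terms of degree above $d$ therefore sum to at most $27m2^{-d}$ in modulus. The terms of degree at most $d$ have equal integrals under $\nu_0$ and $\nu_1$. Consequently,
$$\Bigl|\int Q\,d\mu_1-\int Q\,d\mu_0\Bigr|\le54\,m\,2^{-d}.$$
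One step thus changes the expectation of $\Lambda$ by at most $108\,T2^{-n-d}+2T^22^{-2n}$. There are $2^n$ steps. ∎

### C. The Cost of Classical Polarization

**Theorem 4.** *For every $0<a<\frac12$ there is a constant $c>0$ with the following property. Let $a\le\beta<\alpha\le1-a$, and suppose that $\epsilon=\alpha-\beta$ satisfies $40\cdot2^{-n/2}\le\epsilon\le c$. If two $T$-query samplers separate $\alpha$ from $\beta$, then*
$$T\ge c\,\min\{2^{c/\epsilon},\,2^{n/2}\}.$$

*Proof.* Take $c=\min\{ac_0/3,\ 1/1728\}$ and $d=\lfloor ac_0/(3\epsilon)\rfloor\ge1$. Let $\nu_0,\nu_1$ be given by Lemma 3, and let $\bar m\in[0,\frac14]$ be the average of their first absolute moments. In Proposition 6, take for $\nu$ the point mass at
$$\frac{(\alpha+\beta)/2-a\bar m}{1-a}\in[0,1].$$
The numbers $\int|\theta|\,d\mu_1$ and $\int|\theta|\,d\mu_0$ have midpoint $(\alpha+\beta)/2$ and differ by at least $3\epsilon$. The first is thus at least $\alpha+\epsilon$, and the second is at most $\beta-\epsilon$. By (15) and Markov's inequality, $D(f)\ge\alpha$ under $\mu_1$, and $D(f)\le\beta$ under $\mu_0$, each with probability at least $0.95$.

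By (16), one of the two expectations of $\Lambda$ is at most $0.1+0.05$, and the other is at least $0.95\cdot0.45$. They differ by more than $\frac14$. One of the two terms in Proposition 6 is therefore at least $\frac18$. Hence $T\ge2^d/864$ or $T\ge2^{n/2}/4$. The claim follows since $2^d\ge\frac12\,2^{c/\epsilon}$. ∎

**Corollary 2 (The logarithmic gap is a relativization barrier).** *Fix $0<a<\frac12$. Let $\alpha(n),\beta(n)\in[a,1-a]$ be polynomial-time computable, with a gap $\alpha(n)-\beta(n)$ which is at least $1/\mathrm{poly}(n)$ and is $o(1/\log n)$. There is an oracle $O=(f_n)$ for which deciding, on input $1^n$, whether $D(f_n)\ge\alpha(n)$ or $D(f_n)\le\beta(n)$ belongs to $\mathrm{QSZK}^O$ but not to $\mathrm{SZK}^O$.*

*Proof.* Membership in $\mathrm{QSZK}^O$ holds for every $O$ by Remark 3. List all pairs of polynomially clocked oracle samplers, with each pair appearing infinitely often.

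The bound of Theorem 4 is superpolynomial in $n$. For the next pair on the list, choose an $n$ for which $f_n$ is not yet fixed, the theorem applies, and its bound exceeds the running time. Fix arbitrarily every other undetermined $f_{n'}$ which the pair can reach on input $1^n$. By Theorem 4, each of the two orientations in Definition 4 fails on some $f_n$ satisfying the promise. Fix such an $f_n$, alternating the orientation between successive appearances of the pair.

Every pair then fails in each orientation on infinitely many inputs. By Theorem 2, the problem is not in $\mathrm{SZK}^O$. ∎

## V. Summary and Conclusions

The trace distance between two efficiently prepared states is represented, to inverse-polynomial accuracy, by the capacity of an efficiently constructed symmetric channel. A wire-tap coset code over this channel polarizes the distance at a cost polynomial in the inverse gap. Trace distance testing and fidelity testing therefore belong to QSZK throughout the inverse-polynomial range. For classical black-box samplers, with thresholds bounded away from 0 and 1, the exponential dependence on the inverse gap in [8] is unavoidable.

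The following questions are not settled here:

1. *The degree of the polynomial.* The exponents in Theorem 3 are large, and no attempt has been made to reduce them.
2. *Unknown unitaries.* Proposition 4 uses the conjugate circuit. This is available for explicit circuits and classical oracles, but not for an arbitrary unitary given as a black box.
3. *The unrelativized classical problem.* Corollary 2 leaves room for a non-relativizing proof that statistical distance testing with an inverse-polynomial gap is in SZK.
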